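\documentclass{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\iot}{\iota(\theta)}
\newcommand{\fix}{\mathrm{Fix}(\theta)}
\newcommand{\poi}{\mathrm{Poin}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\uu}{\mathbf{u}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\grk}{grk}

\begin{document}

\title[Positivity for twisted identities]{Positivity of
Kazhdan--Lusztig--Vogan polynomials for twisted identities}
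\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\theta$ be an involutive automorphism of a Coxeter system $(W,S)$
such that $s\theta(s)$ has order $1$, $2$ or $\infty$ for every $s\in S$.
The twisted identities
\[
\iot=\{\theta(w^{-1})w\mid w\in W\}
\]
index a family of polynomials. These include the Kazhdan--Lusztig
polynomials of all Coxeter groups and the Kazhdan--Lusztig--Vogan
polynomials of symmetric varieties such as
$\mathrm{SL}_{2n}/\mathrm{Sp}_{2n}$. We prove that the polynomials have
nonnegative coefficients and are monotone, and that the inverse
polynomials and the structure constants of the associated Hecke module are
nonnegative too. In general no variety is available. The results are
deduced from local Hodge--Riemann relations for modules supported on an
arrangement of fixed spaces.

We also answer a question of Hultman by showing that the Poincar\'e series
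of $\iot$ factors through $\theta$ under precisely the same condition.
\end{abstract}

\maketitle

\section{Introduction}

Let $(W,S)$ be a Coxeter system of finite rank and $\theta$ an involutive
automorphism of it. The \emph{twisted identities} are the members of
$\iot=\{\theta(w^{-1})w\mid w\in W\}$. For certain Weyl groups they
parametrise the Borel orbits in a symmetric variety \cite{RS}, the main
example being $\mathrm{SL}_{2n}/\mathrm{Sp}_{2n}$. Hultman \cite{H1} found
that much of the combinatorics of these orbits persists in arbitrary
Coxeter groups, provided that $\theta$ has the \emph{no odd flip (NOF)
property}: it flips no edge of the Coxeter graph with an odd label. In
particular, the Bruhat order on $\iot$ is then graded by $\rho=\ell/2$.

The singularities of the orbit closures are measured by the
Kazhdan--Lusztig--Vogan polynomials $P_{x,y}$. These record local
intersection cohomology \cite{LV} and therefore have nonnegative
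coefficients, a fact on which the criteria for rational smoothness in
\cite{H2} depend. By work of Rains and Vazirani \cite{RV} and Marberg
\cite{Ma}, the polynomials can be defined whenever $\theta$ has the NOF
property. When $\theta$ interchanges the factors of $W'\times W'$, they are
the Kazhdan--Lusztig polynomials of $W'$, whose nonnegativity was
conjectured in \cite{KL} and proved by Elias and Williamson \cite{EW}.

Against this background, we consider two problems. The second was posed in
\cite[Section 6.4]{H1}.
\begin{itemize}
\item[1.] Does Kazhdan--Lusztig--Vogan positivity hold for twisted
identities in arbitrary Coxeter groups?
\item[2.] When is the Poincar\'e series of $\iot$ the quotient of those of
$W$ and of the fixed point subgroup $\fix$?
\end{itemize}
One condition governs both. Let $m(s,t)$ denote the order of $st$. We say
that $\theta$ has the \emph{no finite flip (NFF) property} if
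\[
m(s,\theta(s))\in\{1,2,\infty\}\quad\text{for all }s\in S.
\]
For instance, this holds if the Coxeter graph is a tree with a fixed node,
whatever its labels. In the following statement, $(b_x)$ is the canonical
basis of the Hecke module spanned by $\iot$, and $(C_w)$ is the
Kazhdan--Lusztig basis; see Section \ref{ss:KLV}.

\begin{theorem}\label{th:main}
Suppose $\theta$ has the NFF property. Let $x,y,z\in\iot$ and $w\in W$.
\begin{enumerate}
\item[(a)] $P_{x,z}\in\N[q]$.
\item[(b)] If $x\le y$, then $P_{x,z}-P_{y,z}\in\N[q]$.
\item[(c)] The inverse of the matrix
$\bigl((-1)^{\rho(x)+\rho(y)}P_{x,y}\bigr)$ has entries in $\N[q]$.
\item[(d)] $b_xC_w$ is an $\N[v,v^{-1}]$-linear combination of canonical
basis elements.
\end{enumerate}
\end{theorem}

The hypothesis is sharp. If $\theta$ has the NOF property but not the NFF
property, then (d) always fails (Proposition \ref{pr:sharp}), and (a)
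fails already in type $F_4$ (Example \ref{ex:F4}).

\begin{theorem}\label{th:poincare}
We have $\poi(W;q)=\poi(\iot;q)\,\poi(\fix;q)$ if and only if $\theta$ has
the NFF property.
\end{theorem}

Necessity, and sufficiency for finite $W$, were proved in \cite{H1}.

Apart from the case $W'\times W'$, the earlier general positivity theorems
known to us come from geometry. They are due to Lusztig and Vogan
\cite{LV} for symmetric varieties and to Chen and Yi \cite{CY1,CY2} for
their loop spaces. Larson and Romanov \cite{LR} categorified part of the
Lusztig--Vogan module of a real group by bimodules, also by way of
geometry, and such categories are studied algebraically in rank two in
\cite{DRZ}. None of this covers, say, the group whose Coxeter graph is a
path with two edges labelled $5$.

Our proof uses modules of Bott--Samelson type, akin to those in \cite{LR}.
They are supported on the fixed spaces of the conjugates of $\theta$. The
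argument of \cite{EW} imitates the Hodge theory of projective Schubert
varieties. Here even the closed orbit would be the flag variety of $\fix$,
which is usually of infinite dimension, so we work only locally. The local
Hodge--Riemann relations, the deformation of a form along a projective
line, and the use of a factorisation $D^*D$ in place of the weak Lefschetz
theorem are adapted from Williamson \cite{Wi} and from \cite{EW}. In
\cite{Wi}, the decomposition theorem of \cite{EW} is an input. We instead
prove the decomposition theorem and the local relations in a single
induction. The main theorem of \cite{EW} is used only for part (d).

The paper is organised as follows. Section \ref{se:prel} contains
preliminaries, and Section \ref{se:roots} the facts about roots that
follow from the NFF property. The modules are constructed in Section
\ref{se:modules}, and their Hodge theory is developed in Section
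\ref{se:hodge}. Theorems \ref{th:main} and \ref{th:poincare} are proved in
Sections \ref{se:positivity} and \ref{se:poincare}. Section
\ref{se:comments} discusses sharpness and open questions.

\section{Preliminaries}\label{se:prel}

\subsection{Coxeter groups}
We refer to \cite{Hum} for the basic theory. Let $V$ be a real vector
space with a nondegenerate symmetric bilinear form and linearly
independent vectors $\alpha_s$, $s\in S$, such that
$(\alpha_s,\alpha_t)=-2\cos(\pi/m(s,t))$. We take $V$ of minimal
dimension. The permutation $\alpha_s\mapsto\alpha_{\theta(s)}$ extends to
an orthogonal involution $\theta$ of $V$: split the span of the $\alpha_s$
equivariantly into its radical and a complement, and adjoin the dual of
the radical.

The group $W$ acts faithfully on $V$ by $sp=p-(p,\alpha_s)\alpha_s$. We
write $\Phi$ for the set of roots, $\Phi^+$ for the positive roots,
$\Phi_J$ for the roots of the parabolic subgroup $W_J$, and $t_\beta$ for
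the reflection in $\beta$. If $W_J$ is finite, $w_J$ is its longest
element. Fix $\lambda\in V$ with $(\lambda,\alpha_s)=1$ for all $s$. Since
$W$ is discrete in $\mathrm{GL}(V)$, only finitely many $\beta\in\Phi^+$
have \emph{height} $(\lambda,\beta)$ below a given bound. A vector
$f\in V$ is also regarded as the linear function $f(p)=(f,p)$.

\subsection{Twisted identities}
The map $b\mapsto\theta b$ identifies $\iot$ with the conjugacy class $X$
of $\theta$ in $W\rtimes\langle\theta\rangle$. We transfer the Bruhat
order and $\rho=\ell/2$ to $X$, and write $x^w=w^{-1}xw$. Each $x\in X$ is
an orthogonal involution of $V$ and is determined by its fixed space
$V_x$. Note that $V_{x^s}=sV_x$. As $\theta$ preserves $\Phi^+$, no
$x\in X$ negates a root. Equivalently, no root vanishes on $V_x$.

Call $s\in S$ \emph{neutral} for $x$ if $x\alpha_s=\alpha_s$, a
\emph{descent} if $x\alpha_s<0$, and an \emph{ascent} otherwise. In these
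cases we have, respectively, $x^s=x$, $\rho(x^s)=\rho(x)-1$ and
$\rho(x^s)=\rho(x)+1$; see \cite[Section 2]{H1}. Only $\theta$ has no
descent. A \emph{reduced word for $x$} is a word $s_1\cdots s_k$ with
$k=\rho(x)$ and $x=\theta^{s_1\cdots s_k}$. The lifting property
\cite[Lemma 2.7]{H1} shows that, if $s$ is a descent of $z$,
\begin{equation}\label{eq:lift}
x\le z\quad\Longrightarrow\quad x^s\le z\ \text{ and }\ \min(x,x^s)\le z^s.
\end{equation}
By induction, $x\le z$ if and only if $x=\theta^w$ for a subword $w$ of a
given reduced word for $z$.

\subsection{Kazhdan--Lusztig--Vogan polynomials}\label{ss:KLV}
Put $q=v^{-2}$. Let $\HH$ be the Hecke algebra of $W$ over $\Z[v,v^{-1}]$,
with standard basis $(T_w)$, relations $T_s^2=(q-1)T_s+q$, and
Kazhdan--Lusztig basis $(C_w)$, where $C_s=v(T_s+1)$. On the free module
$\MM$ with basis $(a_x)_{x\in X}$, set $A_x=v^{\rho(x)}a_x$ and
\begin{equation}\label{eq:action}
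a_xT_s=\begin{cases}a_{x^s}\\ qa_x\\ qa_{x^s}+(q-1)a_x\end{cases}
\qquad
A_xC_s=\begin{cases}
A_{x^s}+vA_x&\text{($s$ an ascent),}\\
(v+v^{-1})A_x&\text{($s$ neutral),}\\
A_{x^s}+v^{-1}A_x&\text{($s$ a descent).}
\end{cases}
\end{equation}
If $\theta$ has the NOF property, these two equivalent rules make $\MM$ a
right $\HH$-module, and $\MM$ has a unique bar involution which fixes
$A_\theta$ and is compatible with that of $\HH$ \cite{RV,Ma}. There is
then a unique bar invariant element
\[
b_z=\sum_{x\le z}v^{\rho(z)-\rho(x)}P_{x,z}(q)A_x\ \in\
A_z+\sum_{x<z}v\Z[v]A_x .
\]
This defines the polynomials $P_{x,z}$. Under the NFF property, the
existence statements also follow from our arguments; see Remark
\ref{re:existence}.

\subsection{Soergel bimodules}
Let $R$ be the ring of polynomial functions on $V$, with linear functions
in degree $2$. Let $B_s=R\otimes_{R^s}R$, with $1\otimes1$ in degree $-1$.
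Tensor products of the $B_s$ over $R$ are called \emph{Bott--Samelson
bimodules}. We use the following standard facts \cite{So,Li,EW}.
\begin{enumerate}
\item[(S1)] The functor $-\otimes_RB_s$ is self-adjoint. The unit and the
counit are given by bimodule maps of degree $0$.
\item[(S2)] If $m(s,t)<\infty$, there is a bimodule map between the two
alternating products of $B_s$ and $B_t$ with $m(s,t)$ factors which sends
$1\otimes\cdots\otimes1$ to $1\otimes\cdots\otimes1$.
\item[(S3)] The \emph{intersection form} on a Bott--Samelson bimodule,
defined recursively by
$\langle b\otimes r,b'\otimes r'\rangle=\partial_s(\langle b,b'\rangle)rr'$
with $\partial_sr=(r-sr)/\alpha_s$, is unimodular. Hence every bimodule
map between such bimodules has an adjoint bimodule map.
\end{enumerate}

\section{Roots and twisted identities}\label{se:roots}

From here to the end of Section \ref{se:poincare}, $\theta$ has the NFF
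property.

\begin{lemma}\label{le:angle}
If $x\in X$ and $\beta\in\Phi$, then $x\beta=\beta$ or $(\beta,x\beta)=0$
or $(\beta,x\beta)\le-2$.
\end{lemma}
\begin{proof}
After conjugating, we may assume $x=\theta$. Let $\beta$ be a positive
counterexample of minimal height. Then $\gamma=\beta+\theta\beta$ has
$(\gamma,\gamma)>0$. So for some $s\in S$, the vector
$a=\alpha_s+\alpha_{\theta(s)}$ satisfies $(\beta,a)=(\gamma,\alpha_s)>0$.
If $m(s,\theta(s))=\infty$, then $(\alpha_r,a)\le0$ for all $r\in S$,
which is impossible. Hence $s$ commutes with $\theta(s)$, and
$\beta\notin\{\alpha_s,\alpha_{\theta(s)}\}$. Since $w_{\{s,\theta(s)\}}$
commutes with $\theta$, it sends $\beta$ to a positive counterexample of
smaller height.
\end{proof}

Let $J=\{s,t\}$ with $s\ne t$. Removing descents one at a time, we can
write any $x\in X$ as $x=x_0^w$, where $w\in W_J$, $x_0$ has no descent in
$J$, and $\rho(x)=\rho(x_0)+\ell(w)$.

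\begin{lemma}\label{le:ranktwo}
In this situation, the following hold.
\begin{enumerate}
\item[(a)] If $s$ and $t$ are descents of $x$, then $W_J$ is finite.
Either $w=w_J$, or else $m(s,t)=2$, $x_0\alpha_s=\alpha_t$ and
$x=x_0^s=x_0^t$.
\item[(b)] If $s$ is neutral for $x$ and $t$ is a descent, then $W_J$ is
finite and $ws=rw=w_J$ for some $r\in J$ which is neutral for $x_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The involution $x_0$ keeps the positive roots of $\Phi_J$ positive. If it
sends a non-simple one into $\Phi_J$, it must permute
$\{\alpha_s,\alpha_t\}$. This leaves two cases.

In the first case, $x_0$ interchanges $\alpha_s$ and $\alpha_t$. By Lemma
\ref{le:angle}, $m(s,t)\in\{2,\infty\}$. Then $x_0$ fixes no root of
$\Phi_J$, so the hypothesis of (b) cannot hold. Two descents generate a
finite group, so in (a) we have $m(s,t)=2$, and the $W_J$-orbit consists
of $x_0$ and $x_0^s=x_0^t$.

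In the second case, the only roots of $\Phi_J$ that $x_0$ sends into
$\Phi_J$ are those of $\Phi_K$, where $K\subseteq J$ is the set of
generators neutral for $x_0$. Let $r\in J$. If $w\alpha_r\in\Phi_K$, then
$r$ is neutral for $x$. Otherwise $x\alpha_r=w^{-1}x_0w\alpha_r$ lies
outside $\Phi_J$ and has the sign of $w\alpha_r$. In (a), this gives
$w=w_J$. In (b), it gives $K=\{r\}$ for some $r$, with
$w\alpha_s=\pm\alpha_r$ and $w\alpha_t<0$. Since $x=x_0^{rw}$, we have
$\ell(rw)>\ell(w)$, so $w\alpha_s=\alpha_r$. Thus $ws=rw$, and this
element makes both $\alpha_s$ and $\alpha_t$ negative.
\end{proof}

The Hodge--Riemann relations will hold over the convex cones
\[
\Omega_x=\{p\in V_x\mid\beta(p)>0\text{ for all }\beta\in\Psi(x)\},\qquad
\Psi(x)=\{\beta\in\Phi^+\mid x\beta\in\Phi^+\setminus\{\beta\}\}.
\]
The point $\lambda+x\lambda$ lies in $\Omega_x$, and $\alpha_s$ is
positive there unless $s$ is a descent of $x$. The roots $\alpha_s$ and
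$x\alpha_s$ agree on $V_x$, and each belongs to $\Psi(x)$ exactly when $s$
is an ascent. Moreover,
\begin{equation}\label{eq:Psi}
s\bigl(\Psi(x)\setminus\{\alpha_s,x\alpha_s\}\bigr)
=\Psi(x^s)\setminus\{\alpha_s,x^s\alpha_s\}.
\end{equation}
Hence $s\Omega_x\subseteq\Omega_{x^s}$ whenever $s$ is not a descent of
$x$.

\begin{lemma}\label{le:linear}
Let $s_1\cdots s_k$ be a reduced word for $z$. There are
$f_0,\dots,f_k\in V$ and $c_1,\dots,c_k>0$ such that $f_0$ vanishes on
$V_\theta$,
\[
f_i=s_if_{i-1}=f_{i-1}+c_i\alpha_{s_i}\quad(1\le i\le k),
\]
and $f_k$ is positive on $\Omega_x$ for every $x<z$.
\end{lemma}
\begin{proof}
Let $w=s_1\cdots s_k$, $f_0=w\lambda-\theta w\lambda$ and
$f_i=s_if_{i-1}$. Then $f_0$ vanishes on $V_\theta$. With
$\beta_i=s_1\cdots s_{i-1}\alpha_{s_i}$, we have
\[
c_i=-(f_0,\beta_i)=(\lambda,w^{-1}\theta\beta_i)-(\lambda,w^{-1}\beta_i).
\]
Here $w^{-1}\beta_i<0$. Since $\ell(\theta(w)^{-1}w)=2\ell(w)$, no
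positive root is made negative by both $w^{-1}$ and $\theta(w)^{-1}$. Thus
$w^{-1}\theta\beta_i>0$, and $c_i>0$.

Let $\Psi(x,z)$ consist of those $\beta\in\Psi(x)$ for which
$(\beta,x\beta)\ne0$ or $x^{t_\beta}\le z$. Let
$\Omega(x,z)\supseteq\Omega_x$ be the subset of $V_x$ where these roots
are positive. Using only the properties established so far, we show by
induction on $k$ that $f_k(p)>0$ for $x<z$ and $p\in\Omega(x,z)$. Write
$s=s_k$, $\alpha=\alpha_s$ and $z'=z^s$. Note that $f_{k-1}$ vanishes on
$V_{z'}$.

Suppose first that $x\le z'$ and $\alpha(p)\ge0$. Both terms of
$f_k(p)=f_{k-1}(p)+c_k\alpha(p)$ are then nonnegative. The first is
positive if $x\ne z'$, and the second is positive if $x=z'$.

Now suppose that $x\not\le z'$ or $\alpha(p)<0$. By \eqref{eq:lift}, $s$
is not an ascent of $x$, and $y=x^s$ satisfies $y<z'$. Since
$f_k(p)=f_{k-1}(sp)$, it suffices to show $\beta(sp)>0$ for all
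$\beta\in\Psi(y,z')$. If $\beta\notin\{\alpha,y\alpha\}$, this holds
because $s\beta\in\Psi(x,z)$ by \eqref{eq:lift} and \eqref{eq:Psi}. If
$\beta\in\{\alpha,y\alpha\}$, we need $\alpha(sp)>0$. When
$(\alpha,y\alpha)=0$, we have $x=y^{t_\beta}\le z'$, so $\alpha(p)<0$ as
required. Otherwise $c=-(\alpha,y\alpha)\ge2$ by Lemma \ref{le:angle}. The
root $\beta'=t_{y\alpha}\alpha=\alpha+c\,y\alpha$ lies in
$\Psi(y)\setminus\{\alpha,y\alpha\}$. It is not orthogonal to $y\beta'$,
because $\beta'+y\beta'=(1+c)(\alpha+y\alpha)$ has nonpositive norm. By
the case already treated, $(1+c)\alpha(sp)=\beta'(sp)>0$.
\end{proof}

\section{Modules supported on twisted identities}\label{se:modules}

Let $R_x$ be the ring of polynomial functions on $V_x$ and $K_x$ its field
of fractions. For an $R$-module $M$, put $M_x=M\otimes_RK_x$, and let
$m_x$ be the image in $M_x$ of $m\in M$. If $m$ is homogeneous, we give
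$m_x$ the degree $\deg m+\rho(x)$.

\begin{definition}
A \emph{polarised module} is a finitely generated graded $R$-module $M$
such that almost all $M_x$ vanish and $M\to\bigoplus_xM_x$ is injective,
together with a nondegenerate symmetric $K_x$-bilinear form $Q_x$ of
degree $0$ on each $M_x$. A \emph{morphism} $\varphi:M\to M'$ is a
homogeneous $R$-linear map for which there is an $R$-linear map
$\varphi^*:M'\to M$ adjoint to it with respect to every $Q_x$.
\end{definition}

The adjoint is unique and has the same degree as $\varphi$. We write
$\Hom(M,M')$ for the graded $R$-module spanned by the morphisms, and
abbreviate $Q_x(m_x,m'_x)$ to $Q_x(m,m')$. The basic example is
$R_\theta$, with the form given by multiplication.

Let $\Theta_sM=M\otimes_RB_s=M\otimes_{R^s}R$. Use $s$ to identify
$K_{x^s}$ with $K_x$. Since $\alpha_s\neq0$ in $K_x$,
\[
(\Theta_sM)_x=M_x\oplus M_{x^s},\qquad(m\otimes r)_x=r\cdot(m_x,m_{x^s}).
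\]
If $s$ is neutral, the second summand is $M_x$ with scalars twisted by
$s$. If all components of $m\otimes1+m'\otimes\alpha_s$ vanish, then
$m_x\pm\alpha_sm'_x=0$ for all $x$, so $m=m'=0$. We polarise $\Theta_sM$
by the forms
\begin{equation}\label{eq:form}
\alpha_s^{-1}\bigl(Q_x\oplus-\kappa(x,s)Q_{x^s}\bigr),\qquad
\kappa(x,s)=\begin{cases}
\alpha_s^{-1}&\text{($s$ an ascent of $x$),}\\
1&\text{($s$ neutral),}\\
-\alpha_s&\text{($s$ a descent).}
\end{cases}
\end{equation}
Then $(\Theta_s\varphi)^*=\Theta_s\varphi^*$.

\begin{lemma}\label{le:bimodule}
A homogeneous map $B\to B'$ of Bott--Samelson bimodules induces a morphism
$M\otimes_RB\to M\otimes_RB'$ for every polarised module $M$.
\end{lemma}
\begin{proof}
Once the roots are inverted, $B$ and $B'$ split into rank one summands
indexed by subwords. A bimodule map only connects subwords with the same
product in $W$. The intersection form is diagonal in this decomposition,
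and obeys the recursion \eqref{eq:form} with $\kappa$ replaced by $1$. By
(S3), it suffices to show that the product of the factors $\kappa$ along a
subword depends only on $x$ and on the product of the subword in $W$.

Let $t_1\cdots t_l$ be the subword read from right to left. Put
$w_i=t_1\cdots t_i$ and $\beta_i=w_{i-1}\alpha_{t_i}$. The $i$th factor is
$w_{i-1}\kappa(x^{w_{i-1}},t_i)\in K_x$. Two equal adjacent letters
contribute $1$ in total. It remains to compare the two sides of a braid
relation, for arbitrary $x$. We show more generally that, for a reduced
word in $W$, the product depends only on the set
$\{\beta_1,\dots,\beta_l\}$.

The $i$th factor is $1$ if $x\beta_i=\beta_i$. Otherwise it is
$\beta_i^{-1}$ or $-\beta_i$, according as $w_{i-1}^{-1}x\beta_i$ is
positive or negative. This sign is that of $x\beta_i$, unless
$x\beta_i=\pm\beta_j$ for some $j<i$. In the latter case
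$\beta_i=\pm\beta_j$ on $V_x$, and the $j$th and $i$th factors multiply to
$\mp1$, whichever of the two roots comes first.
\end{proof}

We shall often use the degree $1$ morphisms $\mu:\Theta_sM\to M$ and
$\delta:M\to\Theta_sM$ given by $\mu(m\otimes r)=rm$ and
$\delta(m)=\frac12(\alpha_sm\otimes1+m\otimes\alpha_s)$. In components,
$\mu(a,b)=a$ and $\delta(a)=(\alpha_sa,0)$. Hence
\begin{equation}\label{eq:dots}
\mu^*=\delta,\qquad\mu\delta=\alpha_s,\qquad
sf=\Theta_s(f)-(f,\alpha_s)\,\delta\mu\quad(f\in V),
\end{equation}
where a function stands for multiplication by it.

For a word $\uu=s_1\cdots s_k$, let
$B(\uu)=\Theta_{s_k}\cdots\Theta_{s_1}R_\theta$. Its lowest degree part is
spanned by $1_\uu=1\otimes\cdots\otimes1$, of degree $-k$. The space
$B(\uu)_x$ has one coordinate for each subword $w$ of $\uu$ with
$\theta^w=x$. Elements of $B(\uu)$ have coordinates in $R_x$, and those of
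$1_\uu$ all equal $1$. If $\uu$ is a reduced word for $z$, then
$B(\uu)_x\ne0$ exactly when $x\le z$. In that case $B(\uu)_z=K_z$ and
$Q_z(1_\uu,1_\uu)=1$.

Write $\uu\to\uu'$ if some morphism $B(\uu)\to B(\uu')$ sends $1_\uu$ to
$1_{\uu'}$. This relation is transitive and is preserved by appending
letters. By (S2) and Lemma \ref{le:bimodule}, it holds for words that
differ by a braid move. The next lemma is a form of the word property for
twisted involutions; cf.\ \cite{HH}.

\begin{lemma}\label{le:words}
Let $\uu$ be a reduced word for $x$.
\begin{enumerate}
\item[(a)] If $\uu'$ is another reduced word for $x$, then $\uu\to\uu'$.
\item[(b)] If $s$ is not an ascent of $x$, then $\uu\to\uu s$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $\rho(x)$.

(a) Words with the same last letter are related by induction. Suppose the
last letters are $s\ne t$, and apply Lemma \ref{le:ranktwo}(a). If
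$w=w_J$, a braid move relates a reduced word ending in $s$ to one ending
in $t$, and we are done. Otherwise $x=stx_0$ and $x\alpha_s=-\alpha_t$.

If $x_0=\theta$, then $t=\theta(s)$. The map $R^s\to R_\theta$ is onto
because $\alpha_s\notin V_\theta$, and likewise for $t$. So $B(s)$ and
$B(t)$ both equal $R\cdot(1,1)\subseteq K_\theta\oplus K_x$. Their forms
agree, since $\alpha_s=\alpha_t$ on $V_\theta$.

If $x_0\ne\theta$, let $r$ be a descent of $x_0$. Then $x_0\alpha_r$ is a
negative root outside $\Phi_J$, and hence so is $x\alpha_r$. Thus $r$ is a
descent of $x$, and both $\{s,r\}$ and $\{r,t\}$ fall under the first
alternative of Lemma \ref{le:ranktwo}(a). We pass from $s$ to $t$ through
$r$.

(b) If $s$ is a descent, we may assume by (a) that $\uu$ ends in $s$, and
use the map $B_s\to B_s\otimes_RB_s$,
$a\otimes b\mapsto a\otimes1\otimes b$. Suppose $s$ is neutral. If
$x=\theta$, the ideal of $V_\theta$ is generated by $s$-invariant linear
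functions. So $r\mapsto1\otimes r$ is a well defined map
$R_\theta\to B(s)$, and its adjoint is $m\otimes r\mapsto r\partial_sm$.
If $x\neq\theta$, choose a descent $t$ and apply Lemma
\ref{le:ranktwo}(b). With reduced words $\uu_0$ for $x_0$ and $\mathbf w$
for $w$, we get
\[
\uu\to\uu_0\mathbf w\to\uu_0r\mathbf w\to\uu_0\mathbf ws\to\uu s.\qedhere
\]
\end{proof}

For a polarised module $M$ and a reduced word $\uu$ for $x$, define
\[
L_x(M)=\{\varphi(1_\uu)\mid\varphi\in\Hom(B(\uu),M)\},\qquad
N_x(M)=\{m_x\mid m\in L_x(M)\}.
\]
These graded $R$-modules are functorial in $M$. By Lemma \ref{le:words},
they do not depend on $\uu$, and
\begin{equation}\label{eq:tensor}
m\in L_x(M)\ \Longrightarrow\ m\otimes1\in L_x(\Theta_sM)
\quad\text{if $s$ is not an ascent of $x$.}
\end{equation}
The module $N_x(M)$ plays the role of a costalk.

Let $\CC$ be the smallest class of polarised modules that contains
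$R_\theta$ and is closed under the $\Theta_s$, finite orthogonal sums,
graded orthogonal summands, and negation of all the forms. The following
proof is a variant of Libedinsky's light leaves construction \cite{Li}.

\begin{proposition}\label{pr:lattice}
Let $M\in\CC$, $x\in X$ and $s\in S$, and write $\alpha=\alpha_s\in K_x$.
\begin{enumerate}
\item[(a)] $N_x(M)$ is a graded free $R_x$-module which spans $M_x$, and
$Q_x$ induces a surjection $M\to\Hom_{R_x}(N_x(M),R_x)$.
\item[(b)] If $s$ is neutral for $x$, then
$N_x(\Theta_sM)=N_x(M)\otimes_{R^s}R$.
\item[(c)] Suppose $s$ is an ascent of $x$. Put $y=x^s$ and
\[
N=\{(m_x,m_y)\mid m\in L_x(M)+L_y(M)\}\subseteq M_x\oplus M_y.
\]
Then $N_y(\Theta_sM)=N$ and
$N_x(\Theta_sM)=\alpha N\subseteq N_x(M)\oplus N_y(M)$. The sequence
$0\to N_x(M)\to N\to N_y(M)\to0$ is exact.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\uu$ be a reduced word for $x$. We always have
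$Q_x(N_x(M),M)\subseteq R_x$, because $Q_x(\varphi(1_\uu),m)$ is the
coordinate of $\varphi^*m$ at $x$. This gives a criterion: if homogeneous
elements $n_i\in N_x(M)$ form a basis of $M_x$, and the matrix
$(Q_x(n_i,m_j))$ is invertible over $R_x$ for some $m_j\in M$, then the
$n_i$ form a basis of $N_x(M)$, and (a) holds at $x$.

Assertion (a) holds for $R_\theta$ and passes to sums, summands and
negations. So we assume (a) for $M$, and prove (b), (c) and (a) for
$\Theta_sM$. Choose a homogeneous basis $(n_i)$ of $N_x(M)$ and elements
$m_i\in M$ dual to it.

Suppose $s$ is neutral. By \eqref{eq:tensor}, $n_i\otimes1$ and
$\alpha n_i\otimes1$ lie in $N_x(\Theta_sM)$. Their pairings with the
elements $m_j\otimes1$ and $\alpha m_j\otimes1$ form a block diagonal
matrix with blocks
$\left(\begin{smallmatrix}0&2\\2&0\end{smallmatrix}\right)$. The criterion
applies.

Suppose $s$ is an ascent. Identify both $(\Theta_sM)_y$ and
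$(\Theta_sM)_x$ with $M_x\oplus M_y$. The form at $y$ is then
$Q_x\oplus-\alpha^{-1}Q_y$, and the form at $x$ is $\alpha^{-1}$ times
this. Since $R^s\to R_x$ is onto, $N$ is an $R_x$-module. If
$m=\varphi(1_\uu)\in L_x(M)$, then $m_y=0$ and
$m\otimes1=(\Theta_s\varphi)(1_{\uu s})\in L_y(\Theta_sM)$. Together with
\eqref{eq:tensor}, this shows $N\subseteq N_y(\Theta_sM)$. Next,
$\delta(1_\uu)_x=\alpha(1_{\uu s})_x$. Hence $\alpha m'_x\in N_x(M')$ for
every polarised $M'$ and every $m'\in L_y(M')$. Taking $M'=M$ and
$M'=\Theta_sM$, we find that $\alpha N$ is contained in both
$N_x(M)\oplus N_y(M)$ and $N_x(\Theta_sM)$.

Choose a homogeneous basis $(n'_j)$ of $N_y(M)$, dual elements
$m'_j\in M$, and homogeneous lifts $(*,n'_j)\in N$. By Lemma
\ref{le:angle}, some multiple $g\in V$ of $\alpha_s-x\alpha_s$ has
$(g,\alpha_s)=-1$. For $p\in V_x$, we have $g(p)=0$ and $g(sp)=\alpha(p)$.
So $gm'_j\otimes1$ has components $(0,\alpha(m'_j)_y)$. At $y$, the
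pairings of the $(n_i,0)$ and $(*,n'_j)$ with the $m_i\otimes1$ and
$gm'_j\otimes1$ form a block triangular matrix with diagonal blocks $I$
and $-I$. The criterion therefore applies at $y$ and, after multiplying
the basis by $\alpha$, at $x$. All assertions follow.
\end{proof}

Define the \emph{character} $\ch M=\sum_x\grk N_x(M)\,A_x$, where a basis
element of degree $k$ contributes $v^k$ to the graded rank. In the proof
above, $n_i\otimes1$ and $\alpha n_i\otimes1$ have degrees $\deg n_i\mp1$.
The elements $(n_i,0)$ and $(*,n'_j)$ of $N_y(\Theta_sM)$ have degrees
$\deg n_i$ and $\deg n'_j-1$, and their multiples by $\alpha$ in
$N_x(\Theta_sM)$ have degrees one greater. Comparison with
\eqref{eq:action} gives
\begin{equation}\label{eq:character}
\ch\Theta_sM=(\ch M)C_s.
\end{equation}

Let $\langle\,,\rangle$ be the bilinear form on $\MM$ for which the $A_x$
are orthonormal. Call $M\in\CC$ \emph{good} if, for every $M'\in\CC$, the
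Hilbert series of $\Hom(M,M')$ is $\langle\ch M,\ch M'\rangle$ times that
of $R_\theta$.

\begin{lemma}\label{le:good}
The module $R_\theta$ is good. Goodness is preserved by the $\Theta_s$, by
orthogonal sums, by negation of the forms, and by removal of a good
orthogonal summand.
\end{lemma}
\begin{proof}
We have $\Hom(R_\theta,M')\cong N_\theta(M')$. By (S1) and Lemma
\ref{le:bimodule}, $\Hom(\Theta_sM,M')\cong\Hom(M,\Theta_sM')$, and $C_s$
is self-adjoint by \eqref{eq:action}. The rest is additivity.
\end{proof}

\section{The Hodge--Riemann relations}\label{se:hodge}

Let $U$ be a finite-dimensional real vector space with a symmetric form
$Q$ and a finite increasing filtration $(F_dU)_{d\in\Z}$. A vector
$a\in F_dU$ is \emph{primitive of index $d$} if it is orthogonal to
$F_{d-1}U$. We say that $U$ is \emph{HR} if $(-1)^dQ(a,a)>0$ for all $d$
and all nonzero primitive $a$ of index $d$. It is \emph{weakly HR} if the
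same holds with $\ge$. Both properties pass to orthogonal sums and
summands of filtered spaces.

The space $U$ is HR if and only if $Q$ is nondegenerate on each $F_dU$,
with signature $\sum_{i\le d}(-1)^i\dim(F_iU/F_{i-1}U)$. Hence, in a
connected continuous family of forms that are nondegenerate on every
$F_dU$, all members are HR as soon as one is. We call this the
\emph{continuity principle}.

If all degrees of $M\in\CC$ are congruent to $n$ modulo $2$, we may assign
to $M$ the \emph{weight} $n$. For $p\in V_x$, the \emph{fibre} $M(x,p)$ is
the specialisation of $N_x(M)$ and its form at $p$. It is filtered by
letting $F_d$ be the image of the elements of degree at most
$n-\rho(x)+2d$. We give $\Theta_sM$ the weight $n+1$. A morphism of degree
$k$ from weight $n$ to weight $n'$ induces maps
\begin{equation}\label{eq:shift}
F_d\to F_{d+(k+n-n')/2}.
\end{equation}

Call $(x,p)$ \emph{$s$-admissible} if $s$ is not a descent of $x$,
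$p\in\Omega_x$ and $\alpha_s(p)>0$. Then $sp\in\Omega_{x^s}$. Put
\[
U=(\Theta_sM)(x,p),\qquad U'=M(x,p),\qquad U''=M(x^s,sp).
\]
As $\alpha_s(p)\neq0$, Proposition \ref{pr:lattice} gives $U=U'\oplus U''$,
naturally in $M$, and $\mu$ is the projection to $U'$. By \eqref{eq:form},
the form on $U$ is $Q'\oplus-Q''$, where $Q'$ and $Q''$ are positive
multiples of the forms on $U'$ and $U''$, with factors independent of $M$.
There is a filtration preserving linear map $\sigma:U''\to U'$ such that
\begin{equation}\label{eq:glue}
F_dU=\{(a+\sigma b,b)\mid a\in F_dU',\ b\in F_{d+1}U''\}.
\end{equation}
To see this, evaluate a basis of $N_x(\Theta_sM)$ at $p$ and compare
degrees. For an ascent, use the elements $\alpha(n_i,0)$ and
$\alpha(*,n'_j)$, whose first components lie in $N_x(M)$. For neutral $s$,
use $\delta(n_i)$ and $n_i\otimes1$.

We deform the form on $U$ to $Q^\tau=\tau Q'\oplus-Q''$, where
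$0<\tau\le1$.

\begin{lemma}\label{le:deform}
Suppose $U'$ and $U''$ are HR.
\begin{enumerate}
\item[(a)] $(U,Q^\tau)$ is HR for small $\tau$.
\item[(b)] Let $a=(a',a'')\ne0$ lie in the radical of $Q^\tau$ on $F_dU$.
Then $a'$ is nonzero and primitive of index $d+1$, and
$Q''(a'',a'')=\tau Q'(a',a')$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Write the vectors of $F_dU$ as $(\tau^{-1/2}a+\sigma b,b)$. In the
coordinates $(a,b)$, the form $Q^\tau$ tends to $Q'\oplus-Q''$ on
$F_dU'\oplus F_{d+1}U''$ as $\tau\to0$. This limit is nondegenerate and
has the required signature.

(b) By \eqref{eq:glue},
$F_dU'\oplus F_dU''\subseteq F_dU\subseteq F_{d+1}U'\oplus F_{d+1}U''$. So
$a'$ and $a''$ are primitive of index $d+1$. The stated equation is
$Q^\tau(a,a)=0$. It shows that $a'=0$ would force $a''=0$.
\end{proof}

We can now prove the decomposition theorem together with the local
Hodge--Riemann relations. The module $E_z$ below has weight $\rho(z)$. For
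$k\equiv\rho(z)\pmod2$, let $E_z\langle k\rangle$ be $E_z$ with weight $k$
and with forms multiplied by $(-1)^{(k-\rho(z))/2}$. This change does not
affect whether a fibre is HR or weakly HR.

\begin{theorem}\label{th:hodge}
There are good modules $E_z\in\CC$, $z\in X$, with the following
properties.
\begin{enumerate}
\item[(i)] $E_z$ is an orthogonal summand of $B(\uu)$ for a reduced word
$\uu$ for $z$, and $\ch E_z\in A_z+\sum_{x<z}v\N[v]A_x$.
\item[(ii)] $E_z(x,p)$ is HR for all $x\in X$ and $p\in\Omega_x$.
\item[(iii)] If $s$ is a descent of $z$, then $\Theta_sE_{z^s}$ is
isometric to the orthogonal sum of $E_z$ and modules
$E_x\langle\rho(z)\rangle$ with $x<z$.
\item[(iv)] If $s$ is a descent of $z$ and $(x,p)$ is $s$-admissible, then
$(\Theta_sE_{z^s})(x,p)$ is HR for every $Q^\tau$, $0<\tau\le1$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $E_\theta=R_\theta$. Assume the theorem holds for all elements of rank
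at most $n$. For good modules satisfying (i), we have
\begin{equation}\label{eq:hom}
\Hom^k(E_x,E_y)=0\ \text{ if }k<0,\qquad
\Hom^0(E_x,E_y)=\begin{cases}\RR&\text{if }x=y,\\0&\text{otherwise.}\end{cases}
\end{equation}
The first two steps draw consequences of the induction hypothesis.

\smallskip
\textbf{Step 1: descents and neutral generators.}
Suppose $\rho(y)\le n$ and $s$ is not an ascent of $y$. Let $E_y$ be a
summand of $B(\uu)$ as in (i). Composing the morphism of Lemma
\ref{le:words}(b) with inclusion and projection gives
$j:E_y\to\Theta_sE_y$ of degree $-1$, such that $\mu j$ is the identity on
$(E_y)_y$. By \eqref{eq:hom}, $\mu j=1$ and $j^*j=0$. The Gram matrix of
$(j,\delta)$ is thus the invertible matrix
$\left(\begin{smallmatrix}0&1\\1&\alpha_s\end{smallmatrix}\right)$. So
$(j,\delta):E_y\oplus E_y\to\Theta_sE_y$ is split injective, and it is
bijective by comparison of Hilbert series. Inverting the Gram matrix gives
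\begin{equation}\label{eq:split}
1=j\mu+\delta j^*-j\alpha_sj^*\quad\text{on }\Theta_sE_y.
\end{equation}

We claim that $U=(\Theta_sE_y)(x,p)$ is weakly HR for every $Q^\tau$
whenever $(x,p)$ is $s$-admissible. By \eqref{eq:shift}, $j$ lowers the
filtration index by one and $j^*$ preserves it.

Let $\tau<1$, and suppose $a$ is as in Lemma \ref{le:deform}(b). Then
$ja'\in F_dU$, so $Q^\tau(a,ja')=0$. Also $Q^1(a,ja')=0$, because
$j^*a\in F_dU'$ is orthogonal to $a'$. The first component of $ja'$ is
$a'$, so subtraction gives $(1-\tau)Q'(a',a')=0$. This is impossible. By
Lemma \ref{le:deform}(a) and continuity, $U$ is HR for all $\tau<1$.

Let $\tau=1$, and let $a$ be primitive of index $d$. Then $j^*a\in F_dU'$
is orthogonal to $F_dU'$, so $j^*a=0$. By \eqref{eq:split}, $a=j\mu a$,
and this vector is isotropic. The claim follows.

\smallskip
\textbf{Step 2: factorisation of linear functions.}
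Call a module \emph{pure of weight $k$} if it is an orthogonal sum of
modules $E_x\langle k\rangle$ with $\rho(x)\le k$. Call $f\in V$
\emph{effective for $y$} if $f=D^*D$ for a degree $1$ morphism
$D:E_y\to G$ with $G$ pure of weight $\rho(y)-1$. A linear function
vanishing on $V_\theta$ is effective for $\theta$, with $G=0$.

Suppose $\rho(y)\le n$ and $s$ is an ascent of $y$. Suppose also that
$E_{y^s}$ has been constructed, is good, satisfies (i), and is an
orthogonal summand of $\Theta_sE_y$. We claim that if $f$ is effective for
$y$ and $c=-(f,\alpha_s)\ge0$, then $sf$ is effective for $y^s$.

By \eqref{eq:dots}, the morphism
\[
\widetilde D=(\Theta_sD,\sqrt c\,\mu):\Theta_sE_y\to\Theta_sG\oplus E_y
\]
satisfies $\widetilde D^*\widetilde D=sf$. The same is true of its
restriction to $E_{y^s}$. Consider a summand $E_x\langle\rho(y)-1\rangle$
of $G$. If $s$ is an ascent of $x$, its image under $\Theta_s$ is pure of
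weight $\rho(y)$ by (iii). Otherwise, let $D':E_{y^s}\to\Theta_sE_x$ be
the corresponding component of $\widetilde D$. The morphism $j^*D'$ has
degree $0$, so it vanishes by \eqref{eq:hom}. By \eqref{eq:split},
$D'=j\mu D'$, and hence $(D')^*D'=0$. Discarding all such components
proves the claim.

\smallskip
Now let $\rho(z)=n+1$, let $s$ be a descent of $z$, and put
$M=\Theta_sE_{z^s}$. Choose a reduced word for $z$ ending in $s$, and
$f_0,\dots,f_{n+1}$ as in Lemma \ref{le:linear}.

\smallskip
\textbf{Step 3: proof of (iv).}
By repeated use of Step 2, $f=f_n$ is effective for $z^s$, say $f=D^*D$
with $D:E_{z^s}\to G$. Moreover, $(f,\alpha_s)=-c_{n+1}<0$. Let $(x,p)$ be
$s$-admissible and $U=M(x,p)$. The space $(\Theta_sG)(x,p)$ is weakly HR
for every $Q^\tau$, since Step 1 or the induction hypothesis (iv) applies
to each summand of $G$.

Suppose $a$ is as in Lemma \ref{le:deform}(b). The maps $\Theta_sD$ and
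$\Theta_sD^*$ act componentwise, so they are adjoint for $Q^\tau$. The
first raises the filtration index by one and the second preserves it.
Hence $b=(\Theta_sD)a$ is primitive of index $d+1$, and
\begin{align*}
0\le(-1)^{d+1}Q^\tau(b,b)
&=(-1)^{d+1}\bigl(\tau f(p)Q'(a',a')-f(sp)Q''(a'',a'')\bigr)\\
&=\tau\,(f,\alpha_s)\,\alpha_s(p)\cdot(-1)^{d+1}Q'(a',a')<0.
\end{align*}
This is a contradiction. So $Q^\tau$ is nondegenerate on every $F_dU$ for
$0<\tau\le1$. Lemma \ref{le:deform}(a) and continuity give (iv).

\smallskip
\textbf{Step 4: proof of (i) and (iii).}
For every $x$, the fibre $M(x,p)$ is HR for at least one $p\in\Omega_x$.
If $s$ is not a descent of $x$, take $p=\lambda+x\lambda$ and $\tau=1$ in
(iv). If $s$ is an ascent of $x$, then by Proposition \ref{pr:lattice}(c),
multiplication by $\alpha_s$ identifies the filtered spaces $M(x^s,sp)$
and $M(x,p)$, and scales the form by a positive number. This covers the
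remaining elements.

By \eqref{eq:character}, $\ch M\in A_z+\sum_{x<z}\N[v]A_x$. So the degree
$0$ part of $N_x(M)$, if nonzero, maps isomorphically onto the lowest
filtration step of each fibre. That step has index $d=(\rho(x)-n-1)/2$. On
the degree $0$ part, $Q_x$ is real valued, and $(-1)^dQ_x$ is therefore
positive definite. For each $x<z$, choose an orthonormal basis for this
form. Write its members as $\varphi_i(1_\uu)_x$, where
$\varphi_i:B(\uu)\to M$ has degree $0$ and $E_x$ is a summand of $B(\uu)$.

Restrict the $\varphi_i$ to $E_x$. By \eqref{eq:hom},
$\varphi_i^*\varphi_j$ is a scalar. Evaluating on $(E_x)_x$, we see that
it is $(-1)^d$ if $i=j$ and $0$ otherwise. Morphisms belonging to
different $x$ are orthogonal, again by \eqref{eq:hom}. So the images form
an orthogonal summand of $M$ which is a sum of modules
$E_x\langle n+1\rangle$. Its orthogonal complement $M'$ satisfies (i), and
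is good by Lemma \ref{le:good}.

For one descent $s$ of $z$, define $E_z=M'$. For any other descent, the
same argument with $x=z$ splits $E_z$ off $M'$. What remains is a good
module with character in $\sum_xv\Z[v]A_x$. It has no nonzero endomorphism
of degree $0$, so it is zero. This proves (iii).

\smallskip
\textbf{Step 5: proof of (ii).}
The assertion is clear unless $x<z$. Step 2 now shows that $f_{n+1}=D^*D$
for some $D:E_z\to G$ with $G$ pure of weight $n$. Let $p\in\Omega_x$, and
let $a$ lie in the radical of the form on $F_dE_z(x,p)$. Then $Da$ is
primitive of index $d+1$ and isotropic. Since $G(x,p)$ is HR, $Da=0$. Thus
$f_{n+1}(p)a=0$, and $a=0$ by Lemma \ref{le:linear}. By Step 4, $E_z(x,p)$
is HR at some point of the convex set $\Omega_x$. By continuity, it is HR
at every point.
\end{proof}

\begin{remark}\label{re:existence}
The proof of Lemma \ref{le:ranktwo} shows that, if $m(s,t)<\infty$, each
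$\langle s,t\rangle$-orbit in $X$ spans either a parabolic Hecke module or
a rank two module on which $T_s=T_t$. So \eqref{eq:action} defines an
action of $\HH$. By (iii) and \eqref{eq:split}, each $C_s$ acts on the
basis $(\ch E_z)$ by a bar invariant matrix. The antilinear map fixing
this basis is therefore the bar involution of $\MM$.
\end{remark}

\section{Positivity}\label{se:positivity}

We now deduce Theorem \ref{th:main}. For ordinary Kazhdan--Lusztig
polynomials, proofs of monotonicity can be found in \cite{BM,Pl}. Our
proof of (c) follows the treatment of Rouquier complexes in
\cite[Section 6]{EW}. Write $v^kM$ for $M$ with degrees raised by $k$.

\begin{proof}[Proof of Theorem \ref{th:main}]
(a) By \eqref{eq:character}, Theorem \ref{th:hodge}(iii) and induction,
$\ch E_z$ is bar invariant. Hence $\ch E_z=b_z$, that is,
\[
v^{\rho(z)-\rho(x)}P_{x,z}(v^{-2})=\grk N_x(E_z).
\]

(b) Let $M=E_z$, and let $M^x$ be the image of $M$ in $M_x$, graded as a
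quotient of $M$. By Proposition \ref{pr:lattice}(a), $M^x$ is the dual of
$N_x(M)$. So $M^x\otimes_R\RR$ has Hilbert series
$v^{-\rho(z)}P_{x,z}(v^2)$. It suffices to show that the surjection
$M\to M^y\otimes_R\RR$ factors through $M^x$.

Let $m$ be homogeneous with nonzero image in $M^y\otimes_R\RR$, and let
$\uu$ be a reduced word for $y$. For some morphism $\varphi:B(\uu)\to M$,
the coordinate $(\varphi^*m)_y=Q_y(\varphi(1_\uu),m)$ is a nonzero
constant. By degrees, $\varphi^*m$ is a nonzero multiple of $1_\uu$. Since
$x\le y$, we have $(1_\uu)_x\ne0$. Thus $m_x\ne0$, as required.

(c) Follow a reduced word for $x$. Start from $R_\theta$, and for each
letter $s$ replace the current chain complex $Y$ by the cone of
$\delta:vY\to\Theta_sY$. The final complex $Y$ lies in homological degrees
$i\ge0$. Its Euler characteristic is $A_x$, since $A_z(C_s-v)=A_{z^s}$ for
an ascent $s$ of $z$. We check two properties by induction along the word.

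First, $N_y(Y)$ is acyclic for $y\ne x$. Consider the step from $z$ to
$z^s$. For $y\notin\{z,z^s\}$, the old complexes $N_y(Y)$ and $N_{y^s}(Y)$
are acyclic, so $N_y(\Theta_sY)$ is acyclic by Proposition
\ref{pr:lattice}. For $y=z$, the map $N_z(\delta)$ is an isomorphism,
because $N_{z^s}(Y)=0$.

Second, up to homotopy equivalence, $Y_i$ is a sum of modules $v^kE_y$
with $k\le i$. Consider such a summand of the old complex. If $s$ is an
ascent of $y$, it contributes only terms of the permitted kind, by Theorem
\ref{th:hodge}(iii). Otherwise $\Theta_sE_y\cong vE_y\oplus v^{-1}E_y$,
and $\delta$ is an isomorphism onto the first summand, which can be
cancelled by Gaussian elimination.

Cancel all remaining invertible components of the differential. By
\eqref{eq:hom}, a nonzero component $v^kE_y\to v^{k'}E_{y'}$ now has
$k>k'$. The module $E_x$ occurs just once, with $k=i=0$. Let $v^kE_y$ be
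any other summand of $Y_i$. The generator of $N_y(v^kE_y)$ has degree $k$.
It is not a boundary, since every summand mapping nontrivially to $v^kE_y$
has $N_y$ in degrees greater than $k$. By acyclicity, it is not a cycle.
So $Y_{i-1}$ has a summand $v^{k'}E_{y'}$ with $k'<k$. Induction on $i$
gives $k\ge i$, and hence $k=i$. Thus $A_x\in\sum_y\N[-v]\,b_y$, which is
equivalent to (c).

(d) A Soergel bimodule is the image of an idempotent $e$ of degree $0$ on
a sum $B$ of shifted Bott--Samelson bimodules. By Lemma \ref{le:bimodule},
the element
\[
\chi=\sum_y\grk\bigl(eN_y(E_x\otimes_RB)\bigr)A_y
\]
is an additive invariant of its isomorphism class. The split Grothendieck
ring of Soergel bimodules is $\HH$, with $[B_s]=C_s$ \cite{So}. By
\eqref{eq:character}, $\chi=b_x\,[eB]$ for Bott--Samelson bimodules, and
hence in general. By \cite[Theorem 1.1]{EW}, we may choose $eB$ with class
$C_w$. Theorem \ref{th:hodge}(iii) and \eqref{eq:split} show that
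$E_x\otimes_RB$ is isomorphic to a sum of modules $v^kE_y$. Each of these
has only scalar endomorphisms of degree $0$. By the Krull--Schmidt
theorem, $e$ is conjugate to the projection onto some of the summands. So
$b_xC_w$ is a sum of elements $v^kb_y$.
\end{proof}

\section{The Poincar\'e series of $\iot$}\label{se:poincare}

The group $\fix$ is a Coxeter group generated by the elements
$w_{\{s,\theta(s)\}}$ with $m(s,\theta(s))<\infty$. Let $\ell_\theta$ be
its length function. Multiplication by one of these generators decreases
$\ell_\theta$ exactly when it decreases $\ell$; see
\cite[Appendix]{Lu1}. The series $\poi(W;q)$, $\poi(\iot;q)$ and
$\poi(\fix;q)$ are the generating functions of $\ell$, $\rho$ and
$\ell_\theta$. Lusztig \cite{Lu2} proved an identity similar to Theorem
\ref{th:poincare} for the set of all twisted involutions.

Let $c(x,w)\in\Z[q]$ be the coefficient of $a_\theta$ in $a_xT_w$. We
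shall sum these polynomials in two ways.

\begin{lemma}\label{le:return}
We have $c(\theta,w)=q^{\ell_\theta(w)}$ if $w\in\fix$, and
$c(\theta,w)=0$ otherwise.
\end{lemma}
\begin{proof}
Let $w=s_1\cdots s_k$ be reduced, and suppose $c(\theta,w)\ne0$. By
\eqref{eq:action}, there are twisted identities $e=g_0,\dots,g_k=e$ such
that, for each $i$, either $g_i=\theta(s_i)g_{i-1}s_i$, or $g_i=g_{i-1}$
and $s_i$ is a descent of this element. In both cases $T_{g_i}$ occurs in
$T_{\theta(s_i)}T_{g_{i-1}}T_{s_i}$ at $q=2$, where all structure
constants are nonnegative. So $T_e$ occurs in $T_{\theta(w)^{-1}}T_w$.
This forces $\theta(w)=w$.

Now let $e\ne w\in\fix$, and let $s$ be a left descent of $w$. Then so is
$t=\theta(s)$, and hence $m(s,t)\le2$. If $s=t$, then
$c(\theta,w)=q\,c(\theta,sw)$. Otherwise $w=stw'$ with $w'\in\fix$ and
$\ell(w')=\ell(w)-2$. Since
$a_\theta T_sT_t=(q-1)a_\theta T_s+qa_\theta$ and $sw'\notin\fix$, we get
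$c(\theta,w)=q\,c(\theta,w')$. Induction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:poincare}]
Necessity is \cite[Proposition 5.1]{H1}. Assume the NFF property. By
\eqref{eq:action}, each $T_s$ multiplies the formal sum $\sum_xa_x$ by
$q$. Hence
\begin{equation}\label{eq:sumx}
\sum_xc(x,w)=q^{\ell(w)},
\end{equation}
and only terms with $\rho(x)\le\ell(w)$ contribute.

Let $u\in W$ be the product of a reduced word for $x$, so that
$a_x=a_\theta T_u$. By Lemma \ref{le:return},
\[
c(x,w)=\sum_{g\in\fix}q^{\ell_\theta(g)}\,[T_g](T_uT_w),
\]
where $[T_g]$ extracts a coefficient. Since
$T_u\sum_wT_w=q^{\ell(u)}\sum_wT_w$, we obtain
\begin{equation}\label{eq:sumw}
\sum_wc(x,w)=q^{\rho(x)}\poi(\fix;q).
\end{equation}

The rearrangements are valid in $\Z[[q]]$. Indeed, $[T_g](T_uT_w)$ is
divisible by $q^{\max(0,\ell(w)-\ell(g))}$, and
$\ell(g)\le2\ell_\theta(g)$. So every term of $c(x,w)$ has order at least
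$\ell(w)/2$, and for each $w$ only finitely many pairs $(x,g)$ with
$\rho(x)\le\ell(w)$ contribute. Summing \eqref{eq:sumx} over $w$ and
\eqref{eq:sumw} over $x$ proves the theorem.
\end{proof}

\section{Further comments and open questions}\label{se:comments}

\subsection{Finite flips}
If $\theta$ flips an edge with an odd label, \eqref{eq:action} need not
define a module. The braid relation fails already in type $A_2$. For even
labels the module exists, but positivity is lost.

\begin{proposition}\label{pr:sharp}
Suppose $\theta$ has the NOF property. Then Theorem \ref{th:main}(d) holds
for all $x$ and $w$ if and only if $\theta$ has the NFF property.
\end{proposition}
\begin{proof}
Suppose $m(s,\theta(s))=2k$ with $2\le k<\infty$. Let
$w_i=s\theta(s)s\cdots$, with $i$ factors, and $x_i=\theta^{w_i}$. The
orbit of $\theta$ under $\langle s,\theta(s)\rangle$ spans a copy of the
regular module of the Hecke algebra of type $I_2(k)$, with top element
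$x_k$. Thus $b_\theta C_{w_i}=b_{x_i}$ for $i\le k$. If $r$ is the last
letter of $w_{k+1}$, then $C_{w_{k+1}}=C_{w_k}C_r-C_{w_{k-1}}$. Therefore
\[
b_\theta C_{w_{k+1}}=(v+v^{-1})b_{x_k}-b_{x_{k-1}}.\qedhere
\]
\end{proof}

\begin{example}\label{ex:F4}
Let $W$ be of type $F_4$, with generators $s_1,\dots,s_4$ in their usual
order, and let $\theta$ reverse the Coxeter graph. Put $w=s_2s_3s_2$,
$x=\theta^{s_2}$, $y=\theta^{s_2s_3}$, $x'=\theta^{s_1}$ and
$z=\theta^{s_1w}$. By the formula just obtained,
\[
b_{x'}C_w-b_y=A_{x'}C_w+v^2b_y-vb_x.
\]
The element $x'$ is the bottom of a free $\langle s_2,s_3\rangle$-orbit,
so this bar invariant element is $b_z$. The coefficient of $A_x$ in it is
$v^3-v$. Hence $P_{x,z}=1-q$.
\end{example}

\begin{question}
Suppose $W$ is irreducible and not dihedral, and $\theta$ has the NOF
property but not the NFF property. Must some $P_{x,z}$ have a negative
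coefficient?
\end{question}

\subsection{Other symmetric pairs}
In geometric terms, we have treated the situation where every root is
complex or compact imaginary. This is why all the spaces $V_x$ have the
same dimension, so that a module is controlled by its generic fibres.
General Lusztig--Vogan modules also involve Cayley transforms and local
systems.

\begin{question}
Does the induction of Section \ref{se:hodge} extend to the categories of
\cite{LR,DRZ}?
\end{question}

\end{document}
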